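\documentclass[a4paper,twoside,11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\tW}{\widetilde W}
\newcommand{\tM}{\widetilde M}

\title[Hypercontractivity for Coxeter and Artin groups]{Sharp hypercontractivity for Coxeter groups and right-angled Artin groups}
\author{Claude}
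\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal hypercontractivity time of the word-length Poisson semigroup on every Coxeter group and every right-angled Artin group $G$: for $1<p\le q<\infty$,
\[
\|P_t:L_p(\widehat G)\to L_q(\widehat G)\|\le1
\qquad\textnormal{if and only if}\qquad
t\ge\frac12\log\frac{q-1}{p-1}.
\]
The case of free groups is the theorem of Xie and Zhang \cite{XZ}. We deduce the result from a sharp inequality with operator coefficients, proved by induction on the length. The induction combines a derivation that shortens words by reflections with two estimates for operator-valued semicircular elements. We also show by example that the optimal time can fail for a conditionally negative word length without $3$-loops.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a discrete group with a fixed generating set and word length $|g|$. Denote by $\widehat G$ the von Neumann algebra of the left regular representation $\lambda$, by $\tau$ its canonical trace, and by $L_p(\widehat G)$ the corresponding $L_p$-spaces. The Poisson semigroup $P_t=e^{-tL}$ is given by
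\[
L(\lambda_g)=|g|\lambda_g,\qquad P_t(\lambda_g)=e^{-t|g|}\lambda_g .
\]

The graph product of a family of groups, indexed by the vertices of a simple graph, is their free product modulo the relations that make the groups at adjacent vertices commute. We call a nontrivial graph product \emph{admissible} if each vertex group is a Coxeter group, $\Z$, or a cyclic group of even order. We always use the union of the standard generating sets. Every nontrivial Coxeter group is admissible, and so is every right-angled Artin group, in particular every free group and every direct product of free groups. The word length of an admissible group is conditionally negative definite (see \cite{BJS} and Section \ref{sect3}), so the maps $P_t$ are unital, completely positive and trace-preserving.

Our main result is the following.

\begin{theorem}\label{thm:hc}
Let $G$ be admissible and let $1<p\le q<\infty$. Then $\|P_tx\|_q\le\|x\|_p$ for all $x\in L_p(\widehat G)$ if and only if
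\[
t\ge\frac12\log\frac{q-1}{p-1}.
\]
\end{theorem}

For $\Z$ this is due to Weissler \cite{Weissler}. For free groups, partial results were obtained in \cite{JPPP,JPPPR,RX}. Xie and Zhang \cite{XZ} then proved the full statement for free products of copies of $\Z$ and $\Z_2$, and Yao \cite{Yao1} gave another proof for free groups. Yao \cite{Yao2} also treated crossed products by $\Z^d$ and by $\Z_n$, $n\ne3$. For Coxeter groups, Junge, Palazuelos, Parcet and Perrin \cite{JPPP} proved non-optimal bounds in general, and optimal $L_2$-$L_q$ bounds for certain triangle groups and even integers $q$. The arguments of \cite{XZ,Yao2} rest on cubic estimates, and the one in \cite{XZ} already fails on $\Z_2^3$. Our proof does not use such estimates.

Theorem \ref{thm:hc} follows from a stronger inequality. By a \emph{tracial algebra} we mean a von Neumann algebra with a faithful normal tracial state, always written $\tau$. For $a\ge0$ let $\Ent(a)=\tau(a\log a)-\tau(a)\log\tau(a)$.

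\begin{theorem}\label{thm:op}
Let $G$ be admissible, let $N$ be a tracial algebra, and let $x=\sum_gx_g\otimes\lambda_g\in N\otimes\C[G]$. For $2\le q<\infty$,
\begin{equation}\label{eq:op}
\|x\|_q^2\le\sum_g(q-1)^{|g|}\|x_g\|_q^2 .
\end{equation}
The reverse inequality holds for $1<q\le2$. Moreover,
\begin{equation}\label{eq:lsi}
\Ent(|x|^2)\le\sum_g\Ent(|x_g|^2)+2\sum_g|g|\,\|x_g\|_2^2 .
\end{equation}
\end{theorem}

For $G=\Z_2$, \eqref{eq:op} is the inequality of Ball, Carlen and Lieb \cite{BCL}; see also \cite{RX}, and \cite{BRW} for $\Z_2^n$. For cyclic groups of order different from $3$ and positive $x$, \eqref{eq:lsi} is proved in \cite{Yao2}. To our knowledge, Theorem \ref{thm:op} is new even for free groups.

As in \cite{Yao2}, we differentiate along $P_tx$ and express the derivative through the spectral measure of a derivation. Two further ingredients then close an induction on the length. The first is a pair of estimates for operator-valued semicircular elements, valid for $2<q<3$ (Proposition \ref{prop:semi}). One of them introduces a semicircular family and the other removes it, and their constants cancel exactly. The second ingredient is the derivation
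\[
\partial\lambda_g=\sum_{\beta\in\Inv(g)}s_\beta\lambda_{r_\beta g}
\]
on a Coxeter group. Here $\beta$ runs over the inversions of $g$, $r_\beta$ is the associated reflection, and $(s_\beta)$ is a free semicircular family. Each $r_\beta g$ is shorter than $g$, so the induction hypothesis applies to $\partial x$, provided that operator coefficients are allowed.

Section \ref{sect2} contains the semicircular estimates, and Section \ref{sect3} the proofs of the two theorems. Section \ref{sect4} treats crossed products and groups acting on spaces with walls, and gives the counterexample.

\section{The semicircular estimates}\label{sect2}

For $x$ in a tracial algebra put $x^\sharp=\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right)$. With the normalized trace on matrices, $\|x^\sharp\|_q=\|x\|_q$. For self-adjoint $X$ and $Y$, let $\mu_{X,Y}$ be the joint spectral measure, at the vector $Y\in L_2$, of left and right multiplication by $X$. It is a positive symmetric measure on $\mathbb R^2$, and
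\[
\int f(a)g(b)\,d\mu_{X,Y}(a,b)=\tau\bigl(f(X)Yg(X)Y\bigr).
\]

Let $\pi$ be an orthogonal representation of a discrete group $K$ on a real Hilbert space $H$. The free Gaussian algebra $\Gamma(H)$ is generated by the operators $s(h)=l(h)+l(h)^*$ on the full Fock space $\mathcal F(H)$, where $l(h)$ is left creation. Given a tracial algebra $N$, set
\[
M=N\mathbin{\bar\otimes}\widehat K\ \subset\ \tM=N\mathbin{\bar\otimes}(\Gamma(H)\rtimes K),
\qquad \lambda_gs(h)\lambda_g^*=s(\pi_gh),
\]
and let $E:\tM\to M$ be the trace-preserving conditional expectation. We call $Y\in\tM$ \emph{linear} if it is a finite sum $\sum_js(h_j)y_j$ with $y_j\in N\otimes\C[K]$. A self-adjoint linear element is an $M$-valued semicircular element in the sense of \cite{Shl}, and equation \eqref{eq:dyson} below is the usual equation for its Cauchy transform. Formulas of the type \eqref{eq:var} are familiar from the study of that equation; compare \cite{MS}. We give a complete proof.

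\begin{lemma}[Variational formula]\label{lem:var}
Let $Y=Y^*$ be linear, let $\eta(y)=E(YyY)$ for $y\in M$, and let $t\ge0$. Then $U_t=E\bigl((1+tY^2)^{-1}\bigr)$ satisfies
\begin{equation}\label{eq:dyson}
U_t+t\,\eta(U_t)U_t=1 .
\end{equation}
Moreover,
\begin{equation}\label{eq:var}
\tau\log(1+tY^2)=\min_u\bigl\{2\tau(u-1-\log u)+t\,\tau(uYuY)\bigr\},
\end{equation}
where $u$ ranges over the positive invertible elements of $M$, and the minimum is attained at $U_t$.
\end{lemma}

\begin{proof}
Represent $\tM$ on $\mathcal F(H)\otimes L_2(N)\otimes\ell_2(K)$, with $\lambda_g$ acting as $\mathcal F(\pi_g)\otimes1\otimes\lambda_g$. Then $M$ preserves the Fock degree, and $E$ is compression to degree zero. The part $C=\sum_jl(h_j)y_j$ of $Y$ raises the degree by one, and $Y-C$ lowers it by one. Since $Y=Y^*$, we have $Y=C+C^*$. The identity $l(h)^*\lambda_gl(h')=\langle h,\pi_gh'\rangle\lambda_g$ shows that $C^*yC\in M$ for $y\in M$, and hence $C^*yC=\eta(y)$.

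Expand $m_n=E(Y^n)$ into words in $C$ and $C^*$. Only Dyck words contribute. A nonempty Dyck word has a unique factorization $C^*w_1Cw_2$ with Dyck words $w_1,w_2$, so by induction every Dyck word lies in $M$. It follows that the odd moments vanish and
\[
m_{2n+2}=\sum_{j=0}^n\eta(m_{2j})\,m_{2n-2j}.
\]
This gives \eqref{eq:dyson} for small $t$, and then for all $t\ge0$ by analyticity.

Let $B_t(u)$ be the expression in braces, and put $U=U_t$. Write $u=U^{1/2}e^hU^{1/2}$ with $h=h^*\in M$, and set $Z=U^{1/2}YU^{1/2}$. From $e^a\ge1+a$ we get
\begin{align*}
\tau(u)&\ge\tau(U)+\tau(hU),\\
\tau(uYuY)&=\int e^{a+b}\,d\mu_{h,Z}\ge\tau(Z^2)+2\tau(hZ^2).
\end{align*}
Also $\tau\log u=\tau\log U+\tau(h)$, because $v\mapsto\tau\log(U^{1/2}e^{vh}U^{1/2})$ has derivative $\tau(h)$. Since $\tau(Z^2)=\tau(UYUY)$ and $E(Z^2)=U^{1/2}\eta(U)U^{1/2}$, equation \eqref{eq:dyson} yields
\[
B_t(u)-B_t(U)\ge2\tau\bigl(h\,(U+tU^{1/2}\eta(U)U^{1/2}-1)\bigr)=0 .
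\]

Thus $b(t)=B_t(U_t)$ is a minimum of affine functions of $t$, with $b(0)=0$, and
\[
b(t')\le b(t)+(t'-t)\,\tau(U_t\eta(U_t)),\qquad t,t'\ge0 .
\]
By \eqref{eq:dyson}, $\tau(U_t\eta(U_t))=\tau\bigl(Y^2(1+tY^2)^{-1}\bigr)$. This is continuous in $t$, so it equals $b'(t)$. Integration gives \eqref{eq:var}.
\end{proof}

For $q>2$, the divided difference of the function $a\mapsto|a|^{q-2}a$ is $(q-1)k_q$, where
\[
k_q(a,b)=\int_0^1|va+(1-v)b|^{q-2}\,dv .
\]
We compare $k_q$ with a kernel that comes from the semicircle law. For $\gamma\in\{\frac12,1\}$ let $T_\gamma(v)=v(1-v)^{-\gamma}$ on $(0,1)$. Let $\phi_\gamma:(0,\infty)\to(0,1)$ be its inverse, with $\phi_\gamma(\infty)=1$. For $2<q<3$ define
\[
J_\gamma(a,b)=\int_0^\infty\Bigl(1-\phi_\gamma\bigl(\rho/|a|\bigr)\phi_\gamma\bigl(\rho/|b|\bigr)\Bigr)\rho^{q-3}\,d\rho .
\]
The integral converges because $1-\phi_\gamma(\rho)=O(\rho^{-1/\gamma})$ at infinity.

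\begin{lemma}[Kernel comparison]\label{lem:kernel}
If $2<q<3$, then $k_q(a,b)\le J_{1/2}(a,b)/J_{1/2}(1,1)$ for all real $a,b$.
\end{lemma}

\begin{proof}
Put $\theta=q-2$. We have $k_q(a,b)\le k_q(|a|,|b|)$, and both sides of the claim are symmetric and homogeneous of degree $\theta$. So we may assume $0\le a\le b=1$. Since $\phi_1(\rho)=\rho/(1+\rho)$, for $a<1$ we have
\[
1-\phi_1(\rho/a)\phi_1(\rho)=\frac1{1-a}\Bigl(\frac1{\rho+1}-\frac{a^2}{\rho+a}\Bigr).
\]
Hence $J_1(a,1)$ is a constant multiple of $(1-a^{1+\theta})/(1-a)$, and therefore
\[
k_q(a,1)=J_1(a,1)/J_1(1,1).
\]

For either value of $\gamma$, the layer-cake formula gives
\[
\theta J_\gamma(a,1)=\int_0^1\!\!\int_0^1\max\{aT_\gamma(v),T_\gamma(v')\}^\theta\,dv\,dv' .
\]
The region $v<v'$ contributes $\int_0^1vT_\gamma(v)^\theta\,dv$. In the region $v'<v$ substitute $v'=wv$. We obtain
\[
\frac{J_\gamma(a,1)}{J_\gamma(1,1)}=\frac12+\frac12\int h_\gamma\,d\nu_\gamma,
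\qquad
h_\gamma(v)=\int_0^1\max\Bigl\{a,\,w\Bigl(\frac{1-v}{1-wv}\Bigr)^{\gamma}\Bigr\}^\theta dw,
\]
where $\nu_\gamma$ is the probability measure on $(0,1)$ with density proportional to $v^{1+\theta}(1-v)^{-\gamma\theta}$. The ratio $(1-v)/(1-wv)$ lies in $(0,1)$ and decreases in $v$. Thus $h_1\le h_{1/2}$, and $h_1$ is nonincreasing. The density $d\nu_1/d\nu_{1/2}$ is increasing, so Chebyshev's integral inequality gives
\[
\int h_1\,d\nu_1\le\int h_1\,d\nu_{1/2}\le\int h_{1/2}\,d\nu_{1/2}.\qedhere
\]
\end{proof}

Let $\sigma_q$ be the $L_q$-norm of a semicircular variable of variance one.

\begin{proposition}[Semicircular estimates]\label{prop:semi}
Let $2<q<3$.
\begin{enumerate}
\item[(i)] If $X=X^*\in M$ and $Y=Y^*$ is linear, then
\[
\int k_q\,d\mu_{X,Y}\le\sigma_q^{-2}\,\|X\|_q^{q-2}\,\|Y\|_q^2 .
\]
\item[(ii)] If $s_1,\dots,s_n$ are free semicircular variables of variance one and $y_1,\dots,y_n\in N$, then
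\[
\Bigl\|\sum_jy_j\otimes s_j\Bigr\|_q^2\le\sigma_q^2\sum_j\|y_j\|_q^2 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By scaling, there is a constant $c_q>0$ such that
\[
|a|^q=c_q\int_0^\infty\Bigl(\frac{a^2}{\rho^2}-\log\Bigl(1+\frac{a^2}{\rho^2}\Bigr)\Bigr)\rho^{q-1}\,d\rho,\qquad a\in\mathbb R .
\]
Hence Lemma \ref{lem:var} gives, for every self-adjoint linear $Y$,
\begin{equation}\label{eq:norm}
\|Y\|_q^q=c_q\int_0^\infty\max_uD_\rho(Y,u)\,\rho^{q-1}\,d\rho,
\end{equation}
where
\[
D_\rho(Y,u)=\frac{\tau(Y^2)-\tau(uYuY)}{\rho^2}-2\tau(u-1-\log u).
\]

(i) Write $\phi=\phi_{1/2}$ and test \eqref{eq:norm} with $u=\phi(\rho/|X|)$. This gives
\begin{equation}\label{eq:tangent}
\|Y\|_q^q\ge A\int\frac{J_{1/2}(a,b)}{J_{1/2}(1,1)}\,d\mu_{X,Y}(a,b)-B\|X\|_q^q,
\end{equation}
with the finite constants
\[
A=c_qJ_{1/2}(1,1),\qquad
B=2c_q\int_0^\infty\bigl(\phi(\rho)-1-\log\phi(\rho)\bigr)\rho^{q-1}\,d\rho .
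\]
To evaluate them, take $M=\C$, $X=1$ and $Y=\sqrt v\,s$, with $s$ semicircular of variance one. Then \eqref{eq:tangent} reads $\sigma_q^qv^{q/2}\ge Av-B$. Equality holds at $v=1$: indeed $\phi(\rho)$ is the positive root of $U+U^2/\rho^2=1$, so it is the maximizer in \eqref{eq:norm} by Lemma \ref{lem:var}. In particular $A-B=\sigma_q^q$.

In general, normalize $\|X\|_q=1$ and $\|Y\|_q=\sigma_q$. The integral in \eqref{eq:tangent} is then at most $(\sigma_q^q+B)/A=1$, and Lemma \ref{lem:kernel} proves (i).

(ii) Take $K$ trivial. Replacing $y_j$ by $y_j^\sharp$, we may assume that the $y_j$ are self-adjoint. We may also assume that they are nonzero and that the numbers $p_j=\|y_j\|_q^2$ have sum one. Put $Y=\sum_jy_j\otimes s_j$ and $Y_j=p_j^{-1/2}y_j\otimes s_j$. For $u\in N$,
\[
\tau(uYuY)=\sum_j\tau(uy_juy_j)=\sum_jp_j\,\tau(uY_juY_j).
\]
Hence $D_\rho(Y,u)=\sum_jp_jD_\rho(Y_j,u)$, and \eqref{eq:norm} gives
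\[
\|Y\|_q^q\le\sum_jp_j\|Y_j\|_q^q=\sigma_q^q.\qedhere
\]
\end{proof}

\begin{remark}
Both estimates are equalities when $K$ is trivial and $Y=X\otimes s$. The point of (i) is that it holds for every representation $\pi$, whereas (ii) will only be applied to a single Fourier coefficient, where $\pi$ plays no role.
\end{remark}

\section{The reflected derivation and proof of the main theorem}\label{sect3}

Let $(W,S)$ be a Coxeter system of arbitrary rank, and let $\Omega$ be a group acting on $W$ by automorphisms that preserve $S$. On $\tW=W\rtimes\Omega$ define $|w\omega|$ to be the Coxeter length of $w$, and define $L$ and $P_t$ by this function. Then $|g^{-1}|=|g|$, and $|g|=0$ exactly when $g\in\Omega$.

The group $\tW$ acts on the root system $\Phi$ of $W$, with $\Omega$ preserving the positive roots. The reflection $r_\beta$ in a root $\beta$ satisfies $r_{-\beta}=r_\beta$, $r_\beta\beta=-\beta$ and $gr_\beta g^{-1}=r_{g\beta}$. Put
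\[
\Inv(g)=\{\beta>0:\ g^{-1}\beta<0\}.
\]
We use two standard facts \cite[\S\S5.6--5.7]{Hum}:
\begin{equation}\label{eq:cox}
\#\Inv(g)=|g|,\qquad |r_\beta g|\le|g|-1\quad\text{for }\beta\in\Inv(g).
\end{equation}

Let $H$ have the orthonormal basis $(e_\beta)_{\beta>0}$, and set $e_{-\beta}=-e_\beta$ and $\pi_ge_\beta=e_{g\beta}$. The map $g\mapsto\sum_{\beta\in\Inv(g)}e_\beta$ is a cocycle whose squared norm is $|g|$, so the length is conditionally negative definite. Form $M\subset\tM$ as in Section \ref{sect2} with $K=\tW$, and write $s_\beta=s(e_\beta)$.

Let $\Phi=\bigsqcup_\alpha\Phi_\alpha$ be a partition into $\tW$-invariant sets, and put $\Inv_\alpha(g)=\Inv(g)\cap\Phi_\alpha$. Define linear maps $\partial_\alpha:N\otimes\C[\tW]\to\tM$ by
\[
\partial_\alpha(y\otimes\lambda_g)=\sum_{\beta\in\Inv_\alpha(g)}y\otimes s_\beta\lambda_{r_\beta g}.
\]
Cocycle derivations with values in Gaussian crossed products are a standard tool; see for instance \cite{JZ}. Our derivation differs from the usual one by the factors $r_\beta$.

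\begin{lemma}[Reflected derivation]\label{lem:der}
Each $\partial_\alpha$ is a $*$-preserving derivation. If $X=X^*\in N\otimes\C[\tW]$ and $q>2$, then
\begin{equation}\label{eq:chain}
\tau\bigl(|X|^{q-2}X\,LX\bigr)=(q-1)\sum_\alpha\int k_q\,d\mu_{X,\partial_\alpha X}.
\end{equation}
\end{lemma}

\begin{proof}
The elements $d_\beta=s_\beta\lambda_{r_\beta}$ satisfy
\[
d_{-\beta}=-d_\beta,\qquad \lambda_gd_\beta\lambda_g^*=d_{g\beta},\qquad d_\beta^*=\lambda_{r_\beta}s_\beta=-d_\beta .
\]
If $\epsilon$ is the indicator function of the positive roots, then
\[
\partial_\alpha\lambda_g=\frac12\sum_{\beta\in\Phi_\alpha}\bigl(\epsilon(\beta)-\epsilon(g^{-1}\beta)\bigr)d_\beta\lambda_g .
\]
The Leibniz rule follows, since the coefficients telescope. It implies
\[
(\partial_\alpha\lambda_g)^*=-\lambda_g^*(\partial_\alpha\lambda_g)\lambda_g^*=\partial_\alpha(\lambda_g^*).
\]

The vectors $s_\beta\lambda_{r_\beta g}$, with $\beta>0$ and $g\in\tW$, are orthonormal. By \eqref{eq:cox} we therefore have $\tau(y^*LX)=\sum_\alpha\tau\bigl((\partial_\alpha y)^*\partial_\alpha X\bigr)$ for $y\in N\otimes\C[\tW]$, and only finitely many $\partial_\alpha X$ are nonzero. For a real polynomial $f$, the Leibniz rule now gives
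\[
\tau(f(X)LX)=\sum_\alpha\int\frac{f(a)-f(b)}{a-b}\,d\mu_{X,\partial_\alpha X}(a,b).
\]
Approximating $|a|^{q-2}a$ by polynomials in $C^1[-\|X\|,\|X\|]$ proves \eqref{eq:chain}.
\end{proof}

\begin{proposition}\label{prop:main}
Let $G$ be a subgroup of $\tW$, with the length inherited from $\tW$. Then \eqref{eq:op} holds for all tracial algebras $N$ and all $x\in N\otimes\C[G]$ in each of the following cases.
\begin{enumerate}
\item[(a)] $3\le q<\infty$, and $G$ meets every conjugate of $\Omega$ trivially.
\item[(b)] $2\le q<\infty$, and $G$ is the kernel of a homomorphism $\chi$ from $\tW$ to an abelian group, with $\chi$ injective on $\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
A group as in (b) also satisfies the condition in (a), and $q=2$ is Parseval's identity. So in case (b) we may assume $2<q<3$. In case (a) we use the trivial partition of $\Phi$. In case (b) we use the sets $\Phi_\alpha=\{\beta:\chi(r_\beta)=\alpha\}$, which are invariant because the range of $\chi$ is abelian.

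Call a set of the form $g_1Gg_2$, with $g_1,g_2\in\tW$, a \emph{translate}. The family of translates is closed under inversion and under multiplication by elements of $\tW$. A translate contains at most one element of $\Omega$, because $g_1Gg_1^{-1}\cap\Omega$ is trivial. We prove \eqref{eq:op} for all $N$ and all $x\ne0$ supported in a translate, by induction on the degree
\[
d=\max\{|g|:x_g\ne0\}.
\]
If $d=0$, then $x$ has a single term and there is nothing to prove. Let $d\ge1$.

\emph{Step 1: a bound for the derivative.} Put $X=x^\sharp$, $z=\partial_\alpha x$ and $Y=\partial_\alpha X=z^\sharp$. Then $Y$ is self-adjoint and linear, with $M_2(N)$ in place of $N$. We claim that
\begin{equation}\label{eq:key}
\int k_q\,d\mu_{X,Y}\le\|x\|_q^{q-2}R_\alpha(x),
\qquad
R_\alpha(x)=\sum_g\#\Inv_\alpha(g)\,(q-1)^{|g|-1}\|x_g\|_q^2 .
\end{equation}

In case (a), convexity gives $k_q(a,b)\le\frac12(|a|^{q-2}+|b|^{q-2})$. By H\"older's inequality,
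\[
\int k_q\,d\mu_{X,Y}\le\tau\bigl(|X|^{q-2}E(Y^2)\bigr)
\le\|x\|_q^{q-2}\max\bigl\{\|E(z^*z)\|_{q/2},\ \|E(zz^*)\|_{q/2}\bigr\}.
\]
Write $z=\sum_{\beta>0}s_\beta\xi_\beta$, where
\[
\xi_\beta=\sum_{g:\ \beta\in\Inv(g)}x_g\otimes\lambda_{r_\beta g}.
\]
Each $\xi_\beta$ is supported in a translate and has degree less than $d$. Since $E(z^*z)=\sum_\beta\xi_\beta^*\xi_\beta$, the induction hypothesis and \eqref{eq:cox} give
\[
\|E(z^*z)\|_{q/2}\le\sum_\beta\|\xi_\beta\|_q^2\le R_\alpha(x).
\]
The same argument applied to $x^*$ bounds $E(zz^*)$, because $z^*=\partial_\alpha(x^*)$ and $R_\alpha(x^*)=R_\alpha(x)$. This proves \eqref{eq:key} in case (a).

In case (b), group the terms of $z$ by their Fourier support:
\[
z=\sum_hz_h\lambda_h,\qquad
z_h=\sum_{\beta:\ \beta\in\Inv_\alpha(r_\beta h)}x_{r_\beta h}\otimes s_\beta\in N\mathbin{\bar\otimes}\Gamma(H).
\]
The homomorphism $\chi$ is constant on the support of $x$, and $\chi(r_\beta)=\alpha$ on $\Phi_\alpha$. Hence all $h$ with $z_h\neq0$ lie in a single coset of $G$. They also satisfy $|h|<d$. On the algebraic crossed product, the map
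\begin{equation}\label{eq:coaction}
\sum_hz_h\lambda_h\longmapsto\sum_h(z_h\lambda_h)\otimes\lambda_h
\end{equation}
is a trace-preserving $*$-homomorphism, so it preserves $L_q$-norms. Apply the induction hypothesis to the image of $z$, with coefficient algebra $\tM$. Then use Proposition \ref{prop:semi}(ii) and \eqref{eq:cox}. We get
\begin{align*}
\|z\|_q^2&\le\sum_h(q-1)^{|h|}\|z_h\|_q^2\\
&\le\sigma_q^2\sum_g\sum_{\beta\in\Inv_\alpha(g)}(q-1)^{|r_\beta g|}\|x_g\|_q^2
\le\sigma_q^2R_\alpha(x).
\end{align*}
Since $\|Y\|_q=\|z\|_q$, Proposition \ref{prop:semi}(i) gives \eqref{eq:key}.

\emph{Step 2: integration.} The element $x(t)=\sum_ge^{-t|g|}x_g\otimes\lambda_g$ is nonzero and has the same support as $x$, so \eqref{eq:key} applies to it. With $X(t)=x(t)^\sharp$,
\[
-\frac d{dt}\|x(t)\|_q^2=2\|x(t)\|_q^{2-q}\,\tau\bigl(|X(t)|^{q-2}X(t)\,LX(t)\bigr).
\]
By \eqref{eq:chain} and \eqref{eq:key}, this is at most
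\[
2(q-1)\sum_\alpha R_\alpha(x(t))=\sum_g2|g|\,e^{-2t|g|}(q-1)^{|g|}\|x_g\|_q^2 .
\]
Integrating over $(0,\infty)$, we obtain
\[
\|x\|_q^2\le\Bigl\|\sum_{g\in\Omega}x_g\otimes\lambda_g\Bigr\|_q^2+\sum_{g\notin\Omega}(q-1)^{|g|}\|x_g\|_q^2 .
\]
The first sum has at most one nonzero term, and \eqref{eq:op} follows.
\end{proof}

Coxeter groups are the case of trivial $\Omega$. The other admissible groups are reached by an embedding in the spirit of Davis and Januszkiewicz \cite{DJ}; a related matrix model for free groups is used in \cite{JPPPR}.

\begin{lemma}\label{lem:embed}
Every admissible group embeds, with lengths preserved, in a group $\ker\chi$ as in Proposition \ref{prop:main}(b).
\end{lemma}

\begin{proof}
Let $G_v$ be the vertex groups. If $G_v$ is a Coxeter group, put $W_v=G_v$. Otherwise $G_v=\langle g_v\rangle$ has order $2m$ with $2\le m\le\infty$. In that case let $W_v=\langle a_v,b_v\rangle$ be the dihedral Coxeter group in which $a_vb_v$ has order $m$. The graph product $W$ of the groups $W_v$ is a Coxeter group.

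For each vertex of the second kind, let $\omega_v$ be the automorphism of $W$ that exchanges $a_v$ and $b_v$ and fixes the other generators. These automorphisms generate an abelian group $\Omega$. Define $\chi:W\rtimes\Omega\to\Omega$ to be the identity on $\Omega$, to send $a_v$ and $b_v$ to $\omega_v$, and to send the other generators of $W$ to the unit.

Define $j:G\to\ker\chi$ by $j(g_v)=a_v\omega_v$ and by the identity on the Coxeter vertex groups. For $k\ge0$,
\[
(a_v\omega_v)^k=\underbrace{a_vb_va_v\cdots}_{k\text{ letters}}\ \omega_v^k .
\]
So $j$ is a well-defined homomorphism, and it preserves the length on each $G_v$. Write $g\in G$ as a reduced product $g_1\cdots g_n$ of nontrivial elements $g_i\in G_{v_i}$. Moving the elements of $\Omega$ to the right gives $j(g)=w_1\cdots w_n\omega$, with $w_i\in W_{v_i}$ and $|w_i|=|g_i|$. In a graph product, reducedness depends only on the sequence $(v_i)$, and the length of a reduced product is the sum of the lengths of its factors \cite{Green,HM}. Hence $|j(g)|=|g|$. In particular, $j$ is injective.
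\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:op}]
Inequality \eqref{eq:op} follows from Proposition \ref{prop:main}(b) and Lemma \ref{lem:embed}. The reverse inequality for $1<q\le2$ follows by duality, since $(q-1)(q'-1)=1$ for the conjugate exponent $q'$. Finally, \eqref{eq:op} is an equality at $q=2$, and
\[
\frac d{dq}\|y\|_q^2\Big|_{q=2}=\frac12\Ent(|y|^2)
\]
for bounded $y$. Comparing right derivatives at $q=2$ gives \eqref{eq:lsi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hc}]
For $N=\C$, \eqref{eq:lsi} says that $\Ent(|x|^2)\le2\|L^{1/2}x\|_2^2$ on $\C[G]$. This extends to the domain of $L^{1/2}$, because $\C[G]$ is a core and $\Ent$ is lower semicontinuous on the positive cone of $L_1$. For a trace-symmetric semigroup of normal unital completely positive maps, this log-Sobolev inequality implies
\[
\|P_t:L_p\to L_q\|\le1\qquad\text{whenever}\qquad e^{2t}\ge\frac{q-1}{p-1}.
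\]
This is the standard noncommutative form of Gross's theorem \cite{Gross,OZ}, used in the same way in \cite{XZ}.

For the converse, take $y=\lambda_g+\lambda_g^*$ with $|g|=1$. Then $P_ty=e^{-t}y$, and
\[
\|1+\varepsilon y\|_p^2=1+(p-1)\varepsilon^2\|y\|_2^2+o(\varepsilon^2).
\]
So contractivity forces $e^{-2t}(q-1)\le p-1$.
\end{proof}

\section{Extension and discussion}\label{sect4}

The operator coefficients make the constant $2$ stable under crossed products, and in particular under tensor products with any other symmetric Markov semigroup. For $G=\Z^d$ and $G=\Z_n$, $n\ne3$, the next statement is due to Yao \cite{Yao2}.

\begin{corollary}[Crossed products]\label{cor:crossed}
Let an admissible group $G$ act on a tracial algebra $N$ by trace-preserving automorphisms. Let $e^{-tB}$ be a trace-symmetric semigroup of normal unital completely positive maps on $N$, and suppose that $\Ent(y^2)\le C\|B^{1/2}y\|_2^2$ for all positive $y$ in the domain of $B^{1/2}$. If $x=\sum_gx_g\lambda_g\in N\rtimes G$ is a finite sum with bounded coefficients in that domain, then
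\[
\Ent(|x|^2)\le\sum_g\bigl(C\|B^{1/2}x_g\|_2^2+2|g|\,\|x_g\|_2^2\bigr).
\]
\end{corollary}

\begin{proof}
By the map \eqref{eq:coaction}, inequality \eqref{eq:lsi} holds in $N\rtimes G$. The hypothesis on $B$ extends to non-positive $y$ because $\Ent(|y|^2)=\Ent(|y^*|^2)$ and
\[
\|B^{1/2}|y|\|_2^2+\|B^{1/2}|y^*|\|_2^2\le2\|B^{1/2}y\|_2^2;
\]
see \cite[Section 2.2]{Yao2}. Apply it to each $x_g$.
\end{proof}

Part (a) of Proposition \ref{prop:main} applies to many more groups. Recall that a space with walls is a set with a family $\mathcal W$ of bipartitions, such that any two points are separated by finitely many of them. The vertices of a $\mathrm{CAT}(0)$ cube complex, with its hyperplanes, are an example.

\begin{corollary}[Spaces with walls]\label{cor:walls}
Let a torsion-free group $G$ act on a space with walls. Fix a point $o$, let $|g|$ be the number of walls separating $o$ from $go$, and assume that $\{g:|g|\le r\}$ is finite for every $r$. Then \eqref{eq:op} holds for $3\le q<\infty$. Consequently, $P_t:L_p(\widehat G)\to L_q(\widehat G)$ is a contraction if
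\[
t\ge\frac12\log\frac{q-1}{p-1},\qquad p\in(1,\tfrac32]\cup\{2\},\qquad q\in\{2\}\cup[3,\infty).
\]
\end{corollary}

\begin{proof}
Let $W=\bigoplus_{\mathcal W}\Z_2$, and let $\Omega=G$ act by permuting the walls. Let $c(g)\in W$ be the indicator of the walls separating $o$ from $go$. Then $g\mapsto(c(g),g)$ is a length-preserving embedding of $G$ in $W\rtimes\Omega$. Every conjugate of $\Omega$ has the form $w\Omega w^{-1}$ with $w\in W$, and its elements have length at most $2|w|$. Its intersection with $G$ is therefore finite, hence trivial, and Proposition \ref{prop:main}(a) applies. Taking $N=\C$ gives the $L_2$-$L_q$ bound. The remaining cases follow by duality and composition.
\end{proof}

A $3$-loop, that is, a relation of length three among the generators, rules out the optimal time \cite{JPPP,XZ}. One may ask whether this is the only obstruction when the word length is conditionally negative definite. It is not.

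\begin{example}[Failure without $3$-loops]\label{ex:counter}
Let $n=2m+1\ge3$, let $C=\langle f\rangle\cong\Z_n$, and let $\F_m$ be free on $t_1,\dots,t_m$. Give $G=C*\F_m$ the generators
\[
t_i,\quad f^{-i}t_i\qquad(1\le i\le m).
\]
Let $\Delta$ be the subgraph of the Cayley graph in which each $f^jt_i$ is joined to $f^j$ and to $f^{j+i}$. This is the complete graph on $C$ with every edge subdivided once. It embeds isometrically in $\{0,1\}^C$, as the set of singletons and pairs.

Every edge of the Cayley graph lies in exactly one copy $g\Delta$, with $gC\in G/C$. The vertex set of $g\Delta$ is $\bigcup_{i=0}^mgCt_i$, where $t_0=e$. So the incidence graph between vertices and copies is the Bass--Serre tree of the graph of groups with vertex groups $C$ and $\{e\}$, joined by $m+1$ edges. Thus the Cayley graph consists of copies of $\Delta$ glued in the pattern of a tree. Every cycle lies in one copy, and so has even length at least six. The word metric is the sum, over all copies, of the distances between nearest-point projections. It therefore embeds isometrically in $\ell_1$, and the word length is conditionally negative definite.

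Every nontrivial element of $C$ has length $2$. Hence the projection $\Pi=\frac1n\sum_j\lambda_{f^j}$, of trace $1/n$, satisfies
\[
P_t\Pi=e^{-2t}\Pi+\frac{1-e^{-2t}}n\ge e^{-2t}\Pi .
\]
So $\|P_t:L_p\to L_q\|\le1$ forces
\[
t\ge\frac12\Bigl(\frac1p-\frac1q\Bigr)\log n .
\]
For fixed $p<q$, this exceeds $\frac12\log\frac{q-1}{p-1}$ once $n$ is large. In fact, no bound for the hypercontractivity time holds uniformly over such groups.
\end{example}

The coordinates of the cubes $\{0,1\}^C$ define walls on this Cayley graph, so the example also shows that torsion-freeness cannot be dropped from Corollary \ref{cor:walls}. Two questions are left open. We do not know whether Corollary \ref{cor:walls} holds for $2<q<3$. Our method also does not reach cyclic vertex groups of odd order $n\ge5$, because the parity of the length is a homomorphism on $\tW$.

\end{document}
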